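\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sfk}{\mathsf k}
\newcommand{\cF}{\mathcal F}
\newcommand{\trt}{\operatorname{tr}_2}
\newcommand{\pfstep}[1]{\smallskip\noindent$\bullet$\ \underline{\textit{#1}}}

\begin{document}

\title{Unique continuation for large potentials in weak $L^{n/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H^1$ solutions of $|\Delta u|\le|V||u|$ in dimension $n\ge3$ which vanish on an open set vanish identically whenever $V$ lies locally in weak $L^{n/2}$. For continuation from open sets, this removes the smallness hypothesis from Stein's 1985 extension of the Jerison--Kenig theorem. By an example of Wolff, the hypothesis cannot be removed for continuation from a point.

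The proof rests on a Carleman estimate whose weight has logarithmic poles where $V$ concentrates. The total strength of the poles is almost linear in their number, whatever their configuration.
\end{abstract}

\maketitle

\section{Introduction}

We study unique continuation for Schr\"odinger operators with scale-critical potentials which are not small on any open set. Throughout, $n\ge3$, $\Delta=\sum\partial_{x_j}^2$, and solutions and potentials may be complex-valued. Recall that $V\in L^{n/2,\infty}_\loc(\Omega)$ means that $\sup_{t>0}t^{n/2}|\{x\in\Omega'\colon|V(x)|>t\}|<\infty$ for all $\Omega'\Subset\Omega$.

\begin{thm}[Unique continuation from open sets]\label{ThmMain}
Let $\Omega\subset\R^n$ be open and connected, and let $V\in L^{n/2,\infty}_\loc(\Omega)$. Suppose that $u\in H^1_\loc(\Omega)$ satisfies $\Delta u\in L^1_\loc(\Omega)$ and
\begin{equation}\label{EqIneq}
|\Delta u|\le|V||u|\quad\text{almost everywhere}.
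\end{equation}
If $u$ vanishes on a nonempty open set, then $u\equiv0$.
\end{thm}

Jerison and Kenig \cite{JK} proved for $V\in L^{n/2}_\loc$ that solutions of \eqref{EqIneq} are trivial if they vanish to infinite order at one point. Stein \cite{St} extended this to potentials whose local weak $L^{n/2}$ norm is \emph{sufficiently small}, and Wolff \cite{Wo92a} showed that this strong form of unique continuation fails when the norm is large. Koch and Tataru \cite{KT02} constructed compactly supported solutions with $V\in L^s$ for any $s<\frac n2$; see also \cite{KN}. These results leave open whether continuation from open sets holds for large potentials in weak $L^{n/2}$. Theorem~\ref{ThmMain} answers this question.

Stein's theorem has been extended to gradient terms by Lu and Wolff \cite{LW}, and to Morrey classes and related classes by Chanillo and Sawyer \cite{CS}, Wolff \cite{Wo90}, and Kinzebulatov and Shartser \cite{KS}. Each of these results requires a scale-invariant norm to be locally small. Large potentials with an isolated inverse square singularity can be handled \cite{Pa}, but an isolated singularity is in any case no obstacle to continuation from open sets. A typical potential which is covered by Theorem~\ref{ThmMain} and by none of these works is
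\[
V=M\sum_{j\ge1}4^j\,1_{B(x_j,2^{-j})},\qquad M\gg1,\quad\{x_j\}\ \text{dense in}\ \Omega.
\]

The main step in the proof is the following estimate. We write $B_r=B(0,r)$ and fix the exponents
\[
p=\frac{2n}{n+2},\qquad p'=\frac{2n}{n-2},\qquad\frac1q=\frac12+\frac5{4n}.
\]
Thus $1<q<p$.

\begin{thm}[Carleman estimate with many poles]\label{ThmC}
There exist $\eps,C,N_0>0$, depending only on $n$, with the following property. Let $N\ge N_0$, let $y_1,\dots,y_N\in\overline{B_1}$ be not necessarily distinct points, and put
\[
L=\log N,\qquad d(x)=\min_j|x-y_j|,\qquad\Pi(x)=\prod_{j=1}^N\frac{|x-y_j|}2.
\]
Suppose that $V\in L^\infty(\R^n)$ satisfies
\begin{equation}\label{EqSmall}
\int_{B(x,d(x)/4)}|V|^{n/2}\le\eps\quad\text{for all }x\in\R^n.
\end{equation}
Then for all $u\in C_c^\infty(B_1)$,
\begin{equation}\label{EqC}
\bigl\|\Pi^{CL^2}u\bigr\|_{L^2}\le e^{CNL^2}\bigl\|\Pi^{L^2}(\Delta-V)u\bigr\|_{L^q}.
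\end{equation}
\end{thm}

For $V$ supported in $\overline{B_1}$, one can arrange \eqref{EqSmall} with $N\lesssim1+\int|V|^{n/2}$ (Lemma~\ref{LemmaPierce}). The estimate thus depends on $V$ only through its critical norm. In the quantitative results of Davey \cite{Da}, Dehman, Ervedoza, and Thabouti \cite{DET}, Caro, Ervedoza, and Thabouti \cite{CET}, and Malinnikova and Zhu \cite{MZ}, large potentials are instead measured in $L^s$ with $s>\frac n2$.

Adapting the weight to the potential or to the solution is an idea of Wolff \cite{Wo92b} and of Koch and Tataru \cite{KT01}. In two dimensions, Donnelly and Fefferman \cite{DF} used weights with many logarithmic singularities. The way we pass from Theorem~\ref{ThmC} to Theorem~\ref{ThmMain} resembles the quasianalyticity theorems of Beurling and Gonchar for rapid limits of rational functions; see \cite{RS}.

\begin{rmk}[Larger potentials]\label{RmkLarger}
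The proof of Theorem~\ref{ThmMain} uses only that $V$ is finite almost everywhere and that, for all $\Omega'\Subset\Omega$,
\begin{equation}\label{EqGrowth}
\int_{\Omega'\cap\{|V|\le H\}}|V|^{n/2}=O\bigl(\log H\,(\log\log H)^{n-3}\log\log\log H\bigr),\qquad H\to\infty.
\end{equation}
For $V\in L^{n/2,\infty}_\loc$, the left hand side is $O(\log H)$. We do not know the optimal rate in \eqref{EqGrowth}.
\end{rmk}

\subsection{Sketch of the proof}

Truncate the potential at height $e^{C\tau}$. The discarded part contributes an error which is exponentially small in $\tau$, and the remaining part requires $N=O(\tau)$ poles. The factor $e^{CN\log^2N}$ in \eqref{EqC} is slightly too large to be beaten by this error. However, for $\tau\sim e^{Ck}$, most balls of radius $h_k=(k\log k)^{-1}$ contain few enough poles. We propagate smallness along a chain of such balls, lowering $\tau$ by a constant factor at each step. The chain covers any prescribed distance since $\sum h_k=\infty$. Most of its translates avoid all exceptional balls since $\sum k^2h_k^n<\infty$.

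For Theorem~\ref{ThmC}, denote by $\trt H$ the sum of the two smallest eigenvalues of a symmetric matrix $H$. Equivalently, $\trt H$ is the minimum of the traces of $H$ over $2$-planes, so it is superadditive. Functions with $\trt D^2\varphi\ge0$ are called $2$-plurisubharmonic \cite{HL}. They form a convex cone which contains $\log|x-y|$, and away from critical points they satisfy the weak form of H\"ormander's pseudoconvexity condition. Our weight $\varphi$ is a sum of regularized logarithms. We show that a local $L^2$ norm of $e^\varphi u$ cannot have a large maximum, using three local estimates:
\begin{enumerate}
\item on annuli around an isolated cluster of poles, we invert the Laplacian with a nonresonant power weight;
\item where $\nabla\varphi$ is large, we use a positive commutator argument;
\item where $\trt D^2\varphi$ is large, we tilt the weight so as to reduce to the previous case.
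\end{enumerate}
The main work is to make one of these applicable at every point while spending only a mass $O(\log^2N)$ on each pole.

\subsection{Outline of the paper}

The local estimates are proved in \S\ref{SLoc}, and the weight is constructed in \S\ref{SW}. We prove Theorem~\ref{ThmC} in \S\ref{SC} and Theorem~\ref{ThmMain} in \S\ref{SU}. In \S\S\ref{SLoc}--\ref{SC}, all potentials are bounded, and all constants depend only on $n$.

\section{Local estimates}\label{SLoc}

We denote by $\eps_0>0$ a sufficiently small dimensional constant.

\subsection{Review of estimates for power weights}

In the coordinates $x=e^t\omega$, $(t,\omega)\in\R\times\Sph^{n-1}$, we have
\[
|x|^{\sigma+\frac{n+2}2}\Delta|x|^{-\sigma-\frac{n-2}2}=Q_\sigma:=(\partial_t-\sigma)^2+\Delta_{\Sph^{n-1}}-\bigl(\tfrac{n-2}2\bigr)^2.
\]
We call $\sigma\ge1$ \emph{nonresonant} if $\operatorname{dist}(\sigma,\Z+\frac n2)\ge\frac14$. Let $\pi_k$ be the projection onto spherical harmonics of degree $k$, and let $\nu_k=k+\frac{n-2}2$. We use two published estimates. The inequality of Jerison and Kenig \cite[Theorem~2.1]{JK} states that
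\begin{equation}\label{EqJK}
\|w\|_{L^{p'}(dt\,d\omega)}\lesssim\|Q_\sigma w\|_{L^p(dt\,d\omega)},\qquad w\in C_c^\infty(\R\times\Sph^{n-1}),
\end{equation}
uniformly for nonresonant $\sigma$. Sogge's estimate \cite{So} on $\Sph^{n-1}$ is
\begin{equation}\label{EqSogge}
\|\pi_k\|_{L^p\to L^2}=\|\pi_k\|_{L^2\to L^{p'}}\lesssim\nu_k^{\frac12-\frac1n}.
\end{equation}
The following consequence is standard; compare \cite{Je,KT01}.

\begin{lemma}[Inverse of the model operator]\label{LemmaInv}
For nonresonant $\sigma$, the inverse $E_\sigma$ of $Q_\sigma$ on $L^2(\R\times\Sph^{n-1})$ has norm $O(\sigma^{-1})$. When restricted to functions on $I\times\Sph^{n-1}$, where $I$ is an interval of length $h\le2$, it satisfies
\[
\|E_\sigma\|_{L^p\to L^{p'}}\lesssim1,\qquad\|E_\sigma\|_{L^p\to L^2}+\|E_\sigma\|_{L^2\to L^{p'}}\lesssim h(\sigma h)^{-\frac12-\frac1n}.
\]
For $I=\R$, these bounds hold with $h=1$.
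\end{lemma}

\begin{proof}
On the range of $\pi_k$, the operator $E_\sigma$ is convolution in $t$ with $g_k=-e^{\sigma t-\nu_k|t|}/(2\nu_k)$ if $\nu_k>\sigma$, and with $g_k=1_{t<0}\,e^{\sigma t}\sinh(\nu_k|t|)/\nu_k$ if $\nu_k<\sigma$. In both cases,
\[
|g_k(t)|\lesssim(\sigma+\nu_k)^{-1}e^{-|\nu_k-\sigma||t|/2}.
\]
This gives the $L^2$ bound. The $L^p\to L^{p'}$ bound follows from \eqref{EqJK} by approximation. For the mixed bounds, use Young's inequality in $t$, then \eqref{EqSogge} and the orthogonality of the $\pi_k$. The squares of both norms are bounded by a constant times
\[
\sum_k\nu_k^{1-\frac2n}\|g_k\|^2_{L^{n/(n-1)}(I-I)}\lesssim\sigma^{-1-\frac2n}\sum_k\bigl(|\nu_k-\sigma|+h^{-1}\bigr)^{-2+\frac2n}\lesssim\sigma^{-1-\frac2n}h^{1-\frac2n}.\qedhere
\]
\end{proof}

Write $P_\varphi=e^\varphi\Delta e^{-\varphi}$. We recall Caccioppoli's inequality. Suppose that $|\nabla\varphi|+|D^2\varphi|\lesssim\gamma$ with $\gamma\ge1$, that $\int|V|^{n/2}\le\eps_0$, and that $(P_\varphi-V)w=f$ on a domain of unit size. For a fixed cutoff $\chi$, pairing with $\chi^2\bar w$ and using Sobolev's inequality gives
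\begin{equation}\label{EqCacc}
\|\chi\nabla w\|_2^2\lesssim\gamma^2\|w\|_2^2+\|f\|_p\|w\|_{p'}.
\end{equation}
The same holds for $Q_\sigma$, with $\gamma=\sigma$.

\begin{lemma}[Long annuli]\label{LemmaAnn}
Let $\sigma$ be nonresonant, $T\ge3$, and $U=\{e^{-T}<|x|<e^T\}$. If $\int_U|V|^{n/2}\le\eps_0$ and $\Delta v=Vv$ in $U$, then
\[
\bigl\||x|^{\sigma-1}v\bigr\|_{L^2(e^{-1}<|x|<e)}\lesssim e^{-cT}\bigl\||x|^{\sigma-1}v\bigr\|_{L^2(U)}.
\]
\end{lemma}

\begin{proof}
Put $\tilde V=|x|^2V$, so that $\int|\tilde V|^{n/2}dt\,d\omega\le\eps_0$. Suppose first that $w$ is compactly supported in $|t|<T$, and let $f=(Q_\sigma-\tilde V)w$. Since $w=E_\sigma f+E_\sigma\tilde Vw$, Lemma~\ref{LemmaInv} gives $\|w\|_{p'}\lesssim\sigma^{-1/2}\|f\|_2$, and then $\sigma\|w\|_2\lesssim\|f\|_2$.

Now let $w=|x|^{\sigma+\frac{n-2}2}v$ and $I(s)=\int_{|t|<s}|w|^2dt\,d\omega$. Apply the preceding estimate to $\chi(t)w$, and bound the commutator term using \eqref{EqCacc}. This gives $I(s)\le C(I(s+1)-I(s))$ for $1\le s\le T-1$. Iteration yields $I(1)\lesssim e^{-2cT}I(T)$, which is the claim.
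\end{proof}

\subsection{Perturbations of power weights}

\begin{definition}[Defect]
A smooth real function $\varphi$ has \emph{defect at most $M$} on $B(x,r)$ if there exist $\sigma\ge0$ and $a\notin B(x,2r)$ so that
\[
r^k\bigl|D^k(\varphi-\sigma\log|\cdot-a|)\bigr|\le M\quad\text{on }B(x,r),\qquad1\le k\le4.
\]
\end{definition}

In this case $r^2\trt D^2\varphi\le2M$, since $\trt D^2\log|x|=0$.

\begin{lemma}[Absorbing linear terms]\label{LemmaLin}
Let $\varphi=\sigma\log|\cdot-a|+\psi$ on $B(x,r)$, where $\sigma\ge0$ and $A=|x-a|\ge2r$. Suppose that $r^k|D^k\psi|\le M$ for $2\le k\le4$, where $M>0$. Then $\varphi$ has defect
\[
\lesssim M+\frac{r^2}A\min\Bigl(|\nabla\psi(x)|,\frac\sigma A\Bigr).
\]
\end{lemma}

\begin{proof}
We may take $x=0$ and $r=1$. The function $\ell_{g,A}(y)=A|g|\log|y+Ag/|g||$ has gradient $g$ at $0$; put $\ell_{0,A}=0$. For $2\le k\le4$ and $y\in B_1$, the map $g\mapsto D^k\ell_{g,A}(y)$ is homogeneous of degree $1$ and has Lipschitz constant $O(A^{-1})$. Let $g=\nabla\varphi(0)$, and note that $\sigma\log|\cdot-a|=\ell_{g-\nabla\psi(0),A}$. Comparing $\varphi$ with $\ell_{g,A}$ gives the defect $O(M+|\nabla\psi(0)|/A)$. Comparing it with $\ell_{g,A'}$ for very large $A'$ gives $O(M+\sigma/A^2)$.
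\end{proof}

From now on, $\delta=\frac1{8n}$.

\begin{prop}[Gain on balls]\label{PropBall}
There exists $K_0$ with the following property. Suppose that on $B(x,r)$ the function $\varphi$ has defect at most $M$ and satisfies $r^2\trt D^2\varphi\ge\kappa\ge K_0$. Assume that
\[
\text{\rm(a)}\quad r|\nabla\varphi(x)|\ge M^n,\qquad\text{or}\qquad\text{\rm(b)}\quad M\le\kappa^{1+\delta}.
\]
If $\int_{B(x,r)}|V|^{n/2}\le\eps_0$ and $\Delta v=Vv$ in $B(x,r)$, then
\[
\|e^\varphi v\|_{L^2(B(x,r/4))}\lesssim\kappa^{-1/2}\|e^\varphi v\|_{L^2(B(x,r))}.
\]
\end{prop}

\begin{proof}
Take $x=0$ and $r=1$. Let $\ell=\sigma\log|\cdot-a|$ be as in the definition of the defect. Note that $M\ge\kappa/2$ is large.

\pfstep{Step 1: commutator estimate in case (a).} Changing $\sigma$ by at most $1$, we may assume it to be nonresonant. Put $\gamma=\sigma/|a|\gtrsim M^n$. On $B_1$, we have $|\nabla\varphi|\sim\gamma$ and $|D^k\varphi|\lesssim\gamma$ for $1\le k\le4$. With $\|w\|_\gamma=\gamma\|w\|_2+\|\nabla w\|_2$, we claim that
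\begin{equation}\label{EqL2}
\kappa^{1/2}\|w\|_\gamma\lesssim\|P_\varphi w\|_2\quad\text{for $w\in H^2$ with compact support in $B_1$.}
\end{equation}
We may take $w$ real. Let $g=\nabla\varphi$ and $H=D^2\varphi$, and write $P_\varphi=\mathcal S+\mathcal A$ with $\mathcal S=\Delta+|g|^2$ and $\mathcal A=-2g\cdot\nabla-\Delta\varphi$. Integration by parts gives
\[
\|P_\varphi w\|_2^2=\|\mathcal Sw\|_2^2+\|\mathcal Aw\|_2^2+\int4H(\nabla w,\nabla w)+4H(g,g)w^2-(\Delta^2\varphi)w^2.
\]
Let $H_0=H(g,g)/|g|^2$. On $g^\perp$ we have $H\ge\kappa-H_0$, and therefore
\[
H(\nabla w,\nabla w)+H(g,g)w^2\ge\kappa|g|^2w^2+(\kappa-H_0)(|\nabla w|^2-|g|^2w^2)-C|g\cdot\nabla w||\nabla w|.
\]
The integral of the middle term equals $-\int(\kappa-H_0)w\,\mathcal Sw-\frac12\int(\Delta H_0)w^2$, and $|\kappa-H_0|+|\Delta H_0|\lesssim\gamma$. Furthermore,
\[
|g\cdot\nabla w|\lesssim|\mathcal Aw|+\gamma|w|,\qquad\|\nabla w\|_2\lesssim\gamma\|w\|_2+\gamma^{-1}\|\mathcal Sw\|_2.
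\]
Since $\gamma$ is large, we obtain $\|P_\varphi w\|_2^2\ge\frac12\|\mathcal Sw\|_2^2+(c\kappa-C)\gamma^2\|w\|_2^2$. This implies \eqref{EqL2}.

\pfstep{Step 2: adding the potential.} We combine \eqref{EqL2} with an $L^p$ parametrix; see \cite{DET} for a related argument. Let $E=|\cdot-a|^{-\frac{n-2}2}E_\sigma|\cdot-a|^{\frac{n+2}2}$, with polar coordinates centered at $a$. This operator inverts $P_\ell$. By Lemma~\ref{LemmaInv} with $h\sim|a|^{-1}$, on $B_1$ its $L^p\to L^{p'}$ norm is $O(1)$, and its $L^p\to L^2$ and $L^2\to L^{p'}$ norms are $O(\gamma^{-\frac12-\frac1n})$. Note also that $\|(P_\varphi-P_\ell)w\|_2\lesssim M\|w\|_\gamma$.

Let $w\in H^2$ be supported in $B_{1/2}$, and let $f=(P_\varphi-V)w$. Put $w_1=\chi E(Vw)$, where $\chi\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$, and put $f_1=P_\varphi w_1-Vw$. By \eqref{EqCacc},
\begin{equation}\label{EqPar}
\|w_1\|_{p'}\lesssim\|Vw\|_p,\qquad M\|w_1\|_\gamma+\|f_1\|_2\lesssim M\gamma^{\frac12-\frac1n}\|Vw\|_p.
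\end{equation}
The function $w_2=w-w_1$ satisfies $P_\varphi w_2=f-f_1$. From \eqref{EqL2} and $w_2=EP_\ell w_2$ we get
\begin{equation}\label{EqPar2}
\kappa^{1/2}\|w_2\|_\gamma\lesssim\|f-f_1\|_2,\qquad\|w_2\|_{p'}\lesssim M\gamma^{-\frac12-\frac1n}\|f-f_1\|_2.
\end{equation}
Since $M^2\gamma^{-2/n}\lesssim1$, it follows that $\|w\|_{p'}\lesssim\|Vw\|_p+M\gamma^{-\frac12-\frac1n}\|f\|_2$. The first term on the right can be absorbed by H\"older's inequality. The second bound in \eqref{EqPar} is then $O(\|f\|_2)$. Together with \eqref{EqPar2}, this gives
\[
\kappa^{1/2}\gamma\|w\|_2\lesssim\|(P_\varphi-V)w\|_2.
\]
Take $w=\chi_0e^\varphi v$, where $\chi_0\in C_c^\infty(B_{1/2})$ equals $1$ on $B_{1/4}$. By \eqref{EqCacc}, the right hand side is $O(\gamma\|e^\varphi v\|_{L^2(B_1)})$. This proves the Proposition in case (a).

\pfstep{Step 3: case (b).} Increase $M$ to $\kappa^{1+\delta}$, and put
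\[
\kappa_1=M^{1-\delta}\le\kappa,\qquad\rho=M^{-\frac12+\delta},\qquad\Xi=M^{3/4}.
\]
Normalize $\|e^\varphi v\|_{L^2(B_1)}=1$. Since $B_{1/4}$ is covered by $O(M^{n/2})$ balls of radius $\rho$, it suffices to rule out that $\|e^\varphi v\|_{L^2(B(x_0,\rho))}>M^{-n}$ for some $x_0\in B_{1/4}$.

Given such $x_0$, let $\mathbf e$ be a unit eigenvector for the largest eigenvalue of $D^2\varphi(x_0)$. This eigenvalue is at least $\kappa_1/2$. Set
\[
\vartheta(y)=\xi\cdot(y-x_0)-\tfrac{\kappa_1}8|y-x_0|^2,\qquad
\xi=\begin{cases}0,&|\nabla\varphi(x_0)|\ge\Xi/2,\\ \Xi\mathbf e,&|\nabla\varphi(x_0)|<\Xi/2.\end{cases}
\]
Let $x_1$ maximize $I(y)=\|e^{\varphi+\vartheta}v\|_{L^2(B(y,\rho))}$ over $\overline{B_{3/4}}$. We have $I(x_1)\ge I(x_0)$ and $\kappa_1\rho^2=M^\delta\gg\log M$. Hence $\vartheta\ge-|\xi|\rho-\kappa_1\rho^2$ at some point of $B(x_1,\rho)$. It follows that
\[
|x_1-x_0|\lesssim\rho+|\xi|/\kappa_1\ll1,\qquad\text{and}\quad\mathbf e\cdot(x_1-x_0)\ge-3\rho\quad\text{if }\xi\ne0.
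\]
We claim that $|\nabla(\varphi+\vartheta)(x_1)|\ge\Xi/4$. On $B_1$, we have $|D^2\varphi|+|D^3\varphi|\lesssim M+|\nabla\varphi(x_0)|$. For $\xi=0$, the claim thus follows from $M\rho\ll\Xi$. For $\xi\ne0$, the vector $\mathbf e$ is an eigenvector of $D^2(\varphi+\vartheta)(x_0)$ with eigenvalue in $[0,CM]$, so Taylor's formula gives
\[
\mathbf e\cdot\nabla(\varphi+\vartheta)(x_1)\ge\Xi/2-CM\rho-CM(\Xi/\kappa_1)^2\ge\Xi/4.
\]
On $B(x_1,4\rho)$, the weight $\varphi+\vartheta$ has defect $O(M\rho^2)=O(M^{2\delta})$ by Lemma~\ref{LemmaLin}, and $\rho^2\trt D^2(\varphi+\vartheta)\ge M^\delta/2$. Since $\rho\Xi=M^{\frac14+\delta}\gg M^{2n\delta}$, case (a) applies on this ball. By maximality, it gives $I(x_1)\lesssim M^{-\delta/2}I(x_1)$, a contradiction.
\end{proof}

\section{Construction of the weight}\label{SW}

We work in the setting of Theorem~\ref{ThmC}. The points $y_j$ are called \emph{poles} and are counted with multiplicity. Put
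\[
X=\{y_1,\dots,y_N\},\qquad\mathcal B_x=B(x,d(x)/4),\qquad\lambda=\lceil(\log L)^2\rceil.
\]
For any fixed $c,C>0$ and large $N$, we have $L^C\ll e^{c\lambda}$ and $e^{C\lambda}\ll N$. We shall fix dimensional constants in the following order: $K_1$; then $K$ and $T$; then $\eps$; and finally $N_0$.

\subsection{Blocks, clusters, and windows}

For $\rho\ge0$ and $z\ne0$, define
\[
\sfk_\rho(z)=\frac1{2n}\log(|z|^{2n}+\rho^{2n})-\log(1+\rho),\qquad
\omega_\rho(z)=\frac{c_n}{|z|^2}\min\Bigl(\frac\rho{|z|},\frac{|z|}\rho\Bigr)^{2n}.
\]
Write $\sfk_\rho(z)=f(\log|z|)$. Then $0<f'\le1$, $f''=2nf'(1-f')\sim|z|^2\omega_\rho(z)$, and $|f'''|+|f''''|\lesssim f''$. The Hessian of $\sfk_\rho$ has the radial eigenvalue $(f''-f')/|z|^2$, and its other eigenvalues equal $f'/|z|^2$. Thus $\Delta\sfk_\rho\ge0$ and $|D^k\sfk_\rho|\lesssim|z|^{-k}$ for $1\le k\le4$. We fix $c_n>0$ so small that
\begin{equation}\label{EqBlock}
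\trt D^2\sfk_\rho(z')\ge\omega_\rho(z)\quad\text{for }|z'-z|\le|z|/4.
\end{equation}
We call $m\,\sfk_\rho(\cdot-y)$ a \emph{block} of mass $m\ge0$ and radius $\rho$.

For $i\in\Z$, join two poles when their distance is at most $e^i$. The components of this graph are the \emph{clusters of level $i$}. Let $N_j(i)$ be the number of poles in the cluster of level $i$ which contains the $j$-th pole. Given an integer $\alpha\ge1$ and $N'\ge2$, put $\Lambda=4\lceil10\log N'\rceil$ and
\[
m_{j,i}=\alpha\min\Bigl(1,\frac{N_j(i+\Lambda)}{N_j(i-\Lambda)}-1\Bigr)1_{N_j(i-\Lambda)\le N'},\qquad
\mathcal T_j^{\alpha,N'}=\sum_{i\in\Z}m_{j,i}\sfk_{e^i}(\cdot-y_j).
\]
The sum is finite. These masses have two properties. First,
\begin{equation}\label{EqMass}
\sum_im_{j,i}\lesssim\alpha\log^2N'.
\end{equation}
Indeed, $m_{j,i}\lesssim\alpha(h(i+\Lambda)-h(i-\Lambda))$ for the nondecreasing function $h(i)=\log\min(N_j(i),2N')$. Second,
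\begin{equation}\label{EqInt}
\sum_{j\in\mathcal C}m_{j,i}\in\Z\quad\text{for every cluster $\mathcal C$ of level $i-\Lambda$},
\end{equation}
because $N_j(i-\Lambda)=|\mathcal C|$ and $N_j(i+\Lambda)$ is constant on $\mathcal C$.

We use two choices of $(\alpha,N')$: the \emph{global pair} $(K,N)$ and the \emph{local pair} $(\lceil L^2/\lambda^2\rceil,e^\lambda)$. Our weight is $\varphi=\sum_j\varphi_j$, where
\begin{equation}\label{EqWeight}
\varphi_j=\lceil L^2\rceil\sfk_0(\cdot-y_j)+\mathcal T_j^{K,N}+\mathcal T_j^{\lceil L^2/\lambda^2\rceil,e^\lambda}+\lceil L^2/\lambda\rceil\sum_{|i|\le300\lambda}\sfk_{\rho_{j,i}}(\cdot-y_j).
\end{equation}
The last sum is the \emph{window} of the pole $y_j$. It supplies convexity near the scale at which the field of the distant poles becomes significant.

To define the radii $\rho_{j,i}$, let $\varphi_j^0$ be given by \eqref{EqWeight} with all $\rho_{j,i}$ replaced by $0$. Let $s_j\ge0$ be the radius of the smallest closed ball around $y_j$ containing at least $e^\lambda$ poles. If $s_j=0$, put $\rho_{j,i}=0$. Otherwise, let $\cF_j=\{l\colon|y_l-y_j|\ge s_j\}$ and
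\[
G_j=\Bigl|\sum_{l\in\cF_j}\nabla\varphi_l^0(y_j)\Bigr|+\Bigl(\sum_{l\in\cF_j}|y_l-y_j|^{-2}\Bigr)^{1/2},\qquad\rho_{j,i}=\min(s_j,e^i/G_j).
\]
Then $G_j\ge1/s_j$, and fewer than $e^\lambda$ poles lie outside $\cF_j$.

By \eqref{EqMass}, the blocks of $\varphi_j$ have total mass $O(L^2)$, so
\begin{equation}\label{EqDer}
|D^k\varphi_j(x)|+|D^k\varphi^0_j(x)|\lesssim L^2|x-y_j|^{-k},\qquad1\le k\le4.
\end{equation}
Let $b_j(x)$ be the sum of $m\,\omega_\rho(x-y_j)$ over all blocks of $\varphi_j$. By \eqref{EqBlock},
\begin{equation}\label{EqKappa}
d(x)^2\trt D^2\varphi\ge\kappa(x):=d(x)^2\sum_jb_j(x)\quad\text{on }\mathcal B_x.
\end{equation}

\begin{lemma}[Effect of the windows]\label{LemmaWin}
For all $x\in\R^n$ and $s>0$,
\[
\sum_{|x-y_j|\ge s}|\nabla(\varphi_j-\varphi_j^0)(x)|\lesssim L^2e^\lambda/s.
\]
\end{lemma}

\begin{proof}
A pole with $s'\le|x-y_j|<2s'$ contributes at most $C(L^2/s')\min(1,s_j/s')^{2n}$. A set of diameter less than $s_j$ containing $y_j$ has fewer than $e^\lambda$ poles. For $l\ge0$, the number of poles in this annulus with $s_j\ge2^{-l}s'$ is therefore $O(2^{ln}e^\lambda)$. Now sum over $l$, and then over $s'=s,2s,4s,\dots$.
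\end{proof}

\subsection{Good points}

For a weight $\tilde\varphi$ and an open set $U\subset\R^n\setminus X$, put
\[
[v]_{\tilde\varphi,U}(x)=\bigl\|d^{-3/4}e^{\tilde\varphi}v\bigr\|_{L^2(U\cap B(x,d(x)/16))}.
\]
The exponent $-\frac34$ serves to make integer masses nonresonant.

\begin{definition}[Good points]\label{DefGood}
A point $x\notin X$ is \emph{$\eta$-good for $\tilde\varphi$} if there is an open set $U$ with
\begin{equation}\label{EqU}
\mathcal B_x\subset U\subset B(x,e^{T+1}d(x)),\qquad d\ge e^{-T-1}d(x)\ \text{on }U,
\end{equation}
so that all solutions of $\Delta v=Vv$ in $U$ satisfy $[v]_{\tilde\varphi,U}(x)\le\eta\sup_U[v]_{\tilde\varphi,U}$. We call $x$ \emph{good} if it is $\frac1{10}$-good for $\varphi$.
\end{definition}

A set satisfying \eqref{EqU} is covered by $O_T(1)$ balls $\mathcal B_{x'}$. Given $T$, we can thus fix $\eps$ so that \eqref{EqSmall} implies $\int_U|V|^{n/2}\le\eps_0$ for all such sets. Taking $U=\mathcal B_x$ and applying Proposition~\ref{PropBall}, we obtain:

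\begin{lemma}[Criterion for goodness]\label{LemmaCrit}
There exists $K_1$ with the following property. Suppose that on $\mathcal B_x$ the weight $\tilde\varphi$ has defect at most $M$ and satisfies $d(x)^2\trt D^2\tilde\varphi\ge\kappa\ge K_1$. If $d(x)|\nabla\tilde\varphi(x)|\ge4M^n$ or $M\le\kappa^{1+\delta/2}$, then $x$ is $\frac1{10}$-good for $\tilde\varphi$.
\end{lemma}

Fix $x\notin X$ and one of the two pairs $(\alpha,N')$, with its associated $\Lambda$. Write $r=d(x)$, $t=\lfloor\log r\rfloor$, and $r_j=|x-y_j|$. Let $J$ be the cluster of level $t+\Lambda/4$ containing a pole nearest to $x$. Let $D\subset J$ be a cluster of level $t-\Lambda/2$ of largest cardinality, and put $J'=J\setminus D$. Choose a pole $a$ in $D$, and put $A=|x-a|$. We consider the condition
\begin{equation}\label{EqOut}
|J|\le N',\qquad r^k\Bigl|D^k\sum_{j\notin J}\varphi_j\Bigr|\le L^{-1}\quad\text{on }B(x,Lr),\quad1\le k\le4.
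\end{equation}
Note that $r_j\gtrsim(N')^{10}r$ for $j\notin J$. By \eqref{EqDer}, condition \eqref{EqOut} therefore always holds for the global pair.

\begin{lemma}[Local structure of the weight]\label{LemmaStruct}
Assume \eqref{EqOut}. Then, with $c>0$ independent of $K$,
\begin{equation}\label{EqLower}
b_j(x)\ge c\alpha r_j^{-2}\quad(j\in J'),\qquad\sum_{j\in D}b_j(x)\ge c\alpha\min(|D|,|J'|)A^{-2}.
\end{equation}
Moreover, if $T$ is large enough, then:
\begin{enumerate}
\item if $J'\ne\emptyset$, then $\kappa(x)\ge c\alpha$, and $\varphi$ has defect $O(L^2\kappa(x)/\alpha)$ on $\mathcal B_x$;
\item if $J'=\emptyset$, then $x$ is good.
\end{enumerate}
\end{lemma}

We fix the integer $K$ so that $cK\ge K_1$.

\begin{proof}
The diameter of $D$ is at most $N'e^{t-\Lambda/2}\le(N')^{-19}r$. For $j\in J$, the integer $i=\lfloor\log r_j\rfloor$ lies in $[t,t+\Lambda/2]$. Hence $N_j(i+\Lambda)\ge|J|$ and $N_j(i-\Lambda)\le N_j(t-\Lambda/2)$. The last number equals $|D|$ for $j\in D$, and it is at most $|J|/2$ for $j\in J'$. Thus $m_{j,i}=\alpha$ for $j\in J'$, and $m_{j,i}\ge\alpha\min(1,|J'|/|D|)$ for $j\in D$. This proves \eqref{EqLower}.

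Move the centers of all blocks of the $\varphi_j$, $j\in D$, to $a$, and write their sum as $f(\log|\cdot-a|)$. In view of the diameter of $D$, the resulting error and its derivatives $r^kD^k$, $k\le4$, are at most $1$ in $|\cdot-a|\ge r/L$. For $|t'-\log A|\le1$ and $2\le k\le4$, we have $|f^{(k)}(t')|\lesssim A^2\sum_{j\in D}b_j(x)$. With $\sigma=f'(\log A)\lesssim L^2|D|$, we conclude that on $\mathcal B_x$,
\begin{equation}\label{EqNormal}
\varphi=\sigma\log|\cdot-a|+\sum_{j\in J'}\varphi_j+\psi,\qquad r^k|D^k\psi|\le C_1(1+\kappa(x)),\quad1\le k\le4,
\end{equation}
where $C_1$ is independent of $K$.

\pfstep{The case $J'\ne\emptyset$.} A pole nearest to $x$ lies in $J'$ or in $D$. In either case, \eqref{EqLower} gives $\kappa(x)\ge c\alpha$, after decreasing $c$. By \eqref{EqDer}, \eqref{EqNormal}, and Lemma~\ref{LemmaLin}, the defect is
\[
\lesssim1+\kappa(x)+L^2r^2\Bigl(\sum_{j\in J'}r_j^{-2}+\min\Bigl(\sum_{j\in J'}\frac1{Ar_j},\frac{|D|}{A^2}\Bigr)\Bigr).
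\]
Since $(Ar_j)^{-1}\le r_j^{-2}+A^{-2}$, this is $O(L^2\kappa(x)/\alpha)$ by \eqref{EqLower}.

\pfstep{The case $J'=\emptyset$.} By \eqref{EqNormal} and Lemma~\ref{LemmaCrit}, the point $x$ is good if $\kappa(x)$ exceeds a dimensional constant $K_2$. Suppose that $\kappa(x)\le K_2$. We have $r\le A\le1.01r$. Let $m$ be the total mass of those blocks of the $\varphi_j$, $j\in D$, whose radius is at most $A$. Since $D=J$ is a union of clusters of each level $\le t+\Lambda/4$, properties \eqref{EqInt} and \eqref{EqWeight} show that $m$ is a positive integer.

Compare $\frac1{2n}\log(e^{2nt'}+\rho^{2n})$ with $t'$ when $\rho\le A$, and with $\log\rho$ when $\rho>A$. The difference is nonnegative, and it is $O(\min(\rho/A,A/\rho)^{2n})$ for $|t'-\log A|\le1$. Summing over the blocks, we find $f_0\in\R$ with
\[
f(t')\ge f_0+mt'\quad(t'\in\R),\qquad f(t')\le f_0+mt'+CK_2\quad(|t'-\log A|\le1).
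\]
The annulus $U=\{e^{-T}A<|\cdot-a|<e^TA\}$ satisfies \eqref{EqU}. On it, $d\sim|\cdot-a|$, and $\varphi-f(\log|\cdot-a|)$ has oscillation $O(1)$ by \eqref{EqOut}. Lemma~\ref{LemmaAnn} with the nonresonant exponent $m+\frac14$ now gives
\[
[v]_{\varphi,U}(x)\lesssim e^{CK_2-cT}\|d^{-3/4}e^\varphi v\|_{L^2(U)}\lesssim T^{1/2}e^{CK_2-cT}\sup_U[v]_{\varphi,U}.
\]
For large $T$, this shows that $x$ is good.
\end{proof}

Applying Lemma~\ref{LemmaStruct} with each of the two pairs gives two restrictions on points which are not good.

\begin{lemma}[Strong fields]\label{LemmaStrong}
If $x\notin X$ is not good, then
\begin{equation}\label{EqBad}
d(x)|\nabla\varphi(x)|+d(x)^2\sum_j|x-y_j|^{-2}\le L^C.
\end{equation}
\end{lemma}

\begin{proof}
Using the global pair, we find that $\kappa(x)\ge K_1$ and that $\varphi$ has defect at most $M=CL^2\kappa(x)$ on $\mathcal B_x$. Neither alternative in Lemma~\ref{LemmaCrit} can hold. Thus $\kappa(x)\le L^{6/\delta}$, and $d(x)|\nabla\varphi(x)|<4M^n\le L^C$. The definition of the defect then gives $d(x)^2|D^2\varphi(x)|\lesssim M+d(x)|\nabla\varphi(x)|\le L^C$. Finally, $\Delta\varphi(x)\ge\sum_j|x-y_j|^{-2}$ due to the first term in \eqref{EqWeight}.
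\end{proof}

\begin{lemma}[Weak fields]\label{LemmaWeak}
Let $x\notin X$. If there is a pole with $s_j>0$, $|x-y_j|\le e^\lambda d(x)$, and $G_jd(x)\le e^{-100\lambda}$, then $x$ is good.
\end{lemma}

\begin{proof}
We verify \eqref{EqOut} for the local pair, for which $\Lambda=40\lambda$. We have $s_j\ge1/G_j\ge e^{100\lambda}r$. A connected subset of $J$ with at most $\lceil e^\lambda\rceil$ elements which contains a pole nearest to $x$ lies within distance $3e^{11\lambda}r<s_j$ of $y_j$. By the definition of $s_j$, it follows that $|J|<e^\lambda$ and $J\cap\cF_j=\emptyset$.

There are fewer than $e^\lambda$ poles outside $J\cup\cF_j$. Their distance from $x$ is $\gtrsim e^{10\lambda}r$, so they contribute $O(L^2e^{-9\lambda})$ to \eqref{EqOut}. On $B(x,Lr)$, the bound \eqref{EqDer} and Lemma~\ref{LemmaWin} give
\[
\Bigl|\sum_{l\in\cF_j}\nabla\varphi_l\Bigr|\lesssim G_j+e^\lambda rL^2G_j^2+L^2e^\lambda G_j,\qquad
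r^k\sum_{l\in\cF_j}|D^k\varphi_l|\lesssim L^2r^2G_j^2\quad(2\le k\le4).
\]
This proves \eqref{EqOut}. By Lemma~\ref{LemmaStruct}, either $x$ is good, or $\kappa(x)\gtrsim L^2/\lambda^2$ and the defect is $O(\lambda^2\kappa(x))$. In the second case the defect is at most $\kappa(x)^{1+\delta/2}$, and Lemma~\ref{LemmaCrit} applies.
\end{proof}

\section{Proof of the Carleman estimate}\label{SC}

The points which are not good are dealt with by perturbing the weight. We write $a_1\lessapprox a_2$ for $a_1\le L^Ca_2$, and we put $R=e^{\lambda/10}$.

\begin{prop}[Perturbation near a bad point]\label{PropPert}
Suppose that $x_0\notin X$ is not good. Put $r=d(x_0)$ and $s=Rr$. Then there exist $0<\mu\lessapprox r^{-2}$ and $\xi\in\R^n$ with $|\xi|\le\mu s/4$ so that every point of $B(x_0,s)\setminus X$ is $\frac12$-good for $\varphi+\vartheta$, where
\[
\vartheta(x)=\xi\cdot(x-x_0)-\mu|x-x_0|^2.
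\]
\end{prop}

\begin{proof}
Write $r_j=|x_0-y_j|$. We call a pole \emph{near} if $r_j\le R^2r$, and \emph{far} otherwise. By \eqref{EqBad},
\begin{equation}\label{EqCount}
\#\{j\colon r_j\le\rho\}\lessapprox\rho^2/r^2,\qquad\rho>0.
\end{equation}

\pfstep{Step 1: near poles.} Let $y_j$ be near. By \eqref{EqCount}, the closed ball of radius $R^4r$ around $y_j$ contains $\lessapprox R^8$ poles. Since $e^\lambda=R^{10}$, this gives $s_j\ge R^4r$. We claim that
\begin{equation}\label{EqG}
e^{-100\lambda}\le G_jr\le e^{2\lambda}.
\end{equation}
The lower bound follows from Lemma~\ref{LemmaWeak}. For the upper bound, note that $|y_l-y_j|\sim r_l$ for $l\in\cF_j$, so the second term in $G_j$ is $\lessapprox1/r$ by \eqref{EqBad}. Next, we have
\[
\sum_{l\in\cF_j}\nabla\varphi_l^0(x_0)=\nabla\varphi(x_0)-\sum_{l\notin\cF_j}\nabla\varphi_l(x_0)-\sum_{l\in\cF_j}\nabla(\varphi_l-\varphi_l^0)(x_0).
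\]
This has size $\lessapprox e^\lambda/r$ by \eqref{EqBad}, \eqref{EqDer}, and Lemma~\ref{LemmaWin}. Replacing $x_0$ by $y_j$ changes the left hand side by $\lessapprox R^2/r$. This proves \eqref{EqG}.

Consequently, every number in $[e^{-102\lambda}r,2R^2r]$ is within a factor $e$ of one of the radii $\rho_{j,i}$. Therefore, for all near poles,
\begin{equation}\label{EqNear}
b_j(x)\gtrsim\frac{L^2}\lambda|x-y_j|^{-2},\qquad x\in Y:=\{x\in B(x_0,s)\colon d(x)\ge e^{-102\lambda}r\}.
\end{equation}

\pfstep{Step 2: far poles.} Put $\beta=\sum_{r_j>4s}b_j(x_0)$. Then $\beta\lessapprox r^{-2}$ by \eqref{EqBad}, and $\sum_jb_j\gtrsim\beta$ on $B(x_0,s)\setminus X$. We claim that
\begin{equation}\label{EqFar}
\sum_{\text{far}}r_j^{-2}\lesssim\beta+L^{-2}r^{-2}.
\end{equation}
We use the notation of Lemma~\ref{LemmaStruct} at $x_0$, for the global pair. The poles outside $J$ contribute $O(N^{-19}r^{-2})$. The far poles in $J'$ contribute $O(\beta)$ by \eqref{EqLower}. It remains to bound $|D|/A^2$ when $D$ contains a far pole.

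In this case $A\ge R^2r/2$, and $\min(|D|,|J'|)/A^2\lesssim\beta$ by \eqref{EqLower}. We may thus assume that $|J'|<|D|$. The vectors $\nabla\varphi_j(x_0)$, $j\in D$, point in almost the same direction and have length at least $L^2/r_j$. Hence
\[
\frac{|D|}A\lesssim|\nabla\varphi(x_0)|+\frac1r+\sum_{r_j\le4s}\frac1{r_j}+\sum_{j\in J',\,r_j>4s}\frac1{r_j}.
\]
The first three terms are $\lessapprox R/r$ by \eqref{EqBad}. Dividing by $A$, we obtain
\[
\frac{|D|}{A^2}\lesssim L^{-2}r^{-2}+\sum_{j\in J',\,r_j>4s}r_j^{-2}+\frac{|J'|}{A^2}\lesssim L^{-2}r^{-2}+\beta.
\]
This proves \eqref{EqFar}.

\pfstep{Step 3: convexity and defect on $Y$.} For $x\in B(x_0,s)$, we have $d(x)\le2s$, so the poles nearest to $x$ are near. Combine \eqref{EqDer}, \eqref{EqNear}, and \eqref{EqFar} with Lemma~\ref{LemmaLin} for $\sigma=0$. For $x\in Y$, this shows that $\kappa(x)\gtrsim L^2/\lambda+\beta d(x)^2$, and that $\varphi$ has defect
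\[
\lesssim\lambda\kappa(x)+(L^2\beta+r^{-2})d(x)^2\quad\text{on }\mathcal B_x.
\]
If $\beta r^2\le L^{-2}$, then Lemma~\ref{LemmaCrit} would show that $x_0$ is good. Hence $\beta r^2>L^{-2}$.

Take $\mu=c\beta$ with a small constant $c>0$. For every $\xi$ and every $x\in Y$, we then have on $\mathcal B_x$
\begin{equation}\label{EqPert}
d(x)^2\trt D^2(\varphi+\vartheta)\ge\tfrac12\kappa(x),\qquad\varphi+\vartheta\ \text{has defect}\ \lesssim\lambda\kappa(x)+L^2\beta d(x)^2.
\end{equation}
This defect is always $O(L^2\kappa(x))$, and it is $O(\lambda\kappa(x))$ when $\beta d(x)^2\le L^{-2}$. By Lemma~\ref{LemmaCrit}, all points of $Y$ are thus $\frac1{10}$-good for $\varphi+\vartheta$, except possibly those in
\[
Z=\{x\in Y\colon\beta d(x)^2\ge L^{-2},\ \kappa(x)\le L^{6/\delta}\}.
\]
The set $Z$ does not depend on $\xi$.

\pfstep{Step 4: choice of $\xi$.} For $x\in Z$, we have $r\lessapprox d(x)\lessapprox r$, and the defect in \eqref{EqPert} is $\lessapprox1$. By \eqref{EqCount}, there are $\lessapprox R^2$ poles in $B(x_0,3s)$. Hence $Z$ is covered by $\lessapprox R^2$ balls $\mathcal B_z$ with $z\in Z$. On each of them, the Hessian bounds used in Step 3 show that $\nabla(\varphi-\mu|\cdot-x_0|^2)$ varies by $\lessapprox1/r$.

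It follows that the set of $\xi$ for which $r|\nabla(\varphi+\vartheta)|\le R^{1/4}$ somewhere on $Z$ has measure $\lessapprox R^{2+n/4}r^{-n}$. The ball $|\xi|\le\mu s/4$ has measure at least $L^{-C}R^nr^{-n}$. Since $2+\frac n4<n$ for $n\ge3$, we can choose $\xi$ in this ball so that $r|\nabla(\varphi+\vartheta)|>R^{1/4}$ on $Z$. The first alternative of Lemma~\ref{LemmaCrit} then holds at all points of $Z$.

Finally, let $x\in B(x_0,s)\setminus(X\cup Y)$. By \eqref{EqG}, a pole $y_j$ nearest to $x$ satisfies $G_jd(x)\le e^{-100\lambda}$. Thus $x$ is good by Lemma~\ref{LemmaWeak}. The oscillation of $\vartheta$ on $B(x,e^{T+1}d(x))$ is $\lessapprox Re^{-102\lambda}$, hence at most $1$. Therefore $x$ is $\frac e{10}$-good for $\varphi+\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmC}]
Let $f=(\Delta-V)u$. For smooth $\vartheta$, put $F_\vartheta=[u]_{\varphi+\vartheta,\R^n\setminus X}$. This function is continuous on $\R^n\setminus X$, tends to $0$ at $X$, and vanishes outside $B_2$, so it attains its maximum. We claim that, for a large constant $C_0$,
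\begin{equation}\label{EqMax}
\max F_0\le e^{C_0NL^2}\|e^\varphi f\|_q.
\end{equation}
We may assume that $u\not\equiv0$. Let $x_0$ be a maximum point of $F_0$. We first find $\vartheta\le N$ and a maximum point $x_1$ of $F_\vartheta$ so that
\begin{equation}\label{EqX1}
x_1\ \text{is $\tfrac12$-good for}\ \varphi+\vartheta,\qquad F_\vartheta(x_1)\ge e^{-N}F_0(x_0).
\end{equation}
If $x_0$ is good, take $\vartheta=0$ and $x_1=x_0$. Otherwise, take $\vartheta$ from Proposition~\ref{PropPert}. Since $\mu s^2\lessapprox R^2$, we have $\vartheta\le\mu s^2\le N$. Moreover, $F_\vartheta(x_0)\ge e^{-\mu sr}F_0(x_0)$. If $|x-x_0|\ge s$, then $B(x,d(x)/16)$ lies outside $B(x_0,7s/8)$, so
\[
F_\vartheta(x)\le e^{-\mu s^2/2}F_0(x_0)<F_\vartheta(x_0).
\]
Thus $F_\vartheta$ attains its maximum in $B(x_0,s)$, which gives \eqref{EqX1}.

Let $U$ be the neighborhood of $x_1$ from Definition~\ref{DefGood}. The Newtonian potential $\Delta^{-1}$ maps $L^q$ to $L^{q^*}$, where $\frac1{q^*}=\frac12-\frac3{4n}$. Since $\int_U|V|^{n/2}\le\eps_0$, a Neumann series solves $u_1=\Delta^{-1}(1_U(Vu_1+f))$, and
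\[
\|u_1\|_{L^2(U)}\lesssim d(x_1)^{3/4}\|u_1\|_{q^*}\lesssim d(x_1)^{3/4}\|f\|_{L^q(U)}.
\]
By \eqref{EqU}, each function $\log|\cdot-y_j|$ has bounded oscillation on $U$, so $\varphi$ has oscillation $O(NL^2)$ there. Hence $[u_1]_{\varphi+\vartheta,U}\le\mathcal E:=e^{CNL^2}\|e^\varphi f\|_q$ on $U$. Applying Definition~\ref{DefGood} to $v=u-u_1$ gives
\[
F_\vartheta(x_1)\le\tfrac12\bigl(F_\vartheta(x_1)+\mathcal E\bigr)+\mathcal E.
\]
In view of \eqref{EqX1}, this proves \eqref{EqMax}.

By Fubini's theorem, $\int d^{n-3/2}e^{2\varphi}|u|^2\lesssim\int_{B_2}F_0^2$. For $|z|\le2$, we have $\log(|z|/4)\le\sfk_\rho(z)\le\log2$. On $B_1$, we therefore have
\[
d\ge\Pi,\qquad e^{-CNL^2}\Pi^{CL^2}\le e^\varphi\le e^{CNL^2}\Pi^{L^2}.
\]
Thus \eqref{EqMax} implies \eqref{EqC}.
\end{proof}

\section{Unique continuation}\label{SU}

\subsection{Propagation of smallness between spheres}

\begin{lemma}[Choice of poles]\label{LemmaPierce}
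Suppose that $V$ is bounded and vanishes outside $B_1$. Then there are at most $\eps^{-1}\int|V|^{n/2}$ points in $\overline{B_1}$ so that \eqref{EqSmall} holds for every collection of poles containing them.
\end{lemma}

\begin{proof}
Call a ball $B$ heavy if $\int_B|V|^{n/2}>\eps$. Successively select pairwise disjoint heavy balls with centers in $\overline{B_1}$, each with radius at most $\frac32$ times the infimum of the radii available at that step. This terminates after at most $\eps^{-1}\int|V|^{n/2}$ steps, and we take the centers of the selected balls.

Let $B(x,r)$ be heavy, and let $x'$ be the point of $\overline{B_1}$ closest to $x$. Then $|x-x'|\le r$, and $B(x',r)\supset B(x,r)\cap B_1$ is heavy. The first selected ball meeting $B(x',r)$ has radius at most $\frac32r$. Thus $d(x)\le\frac72r$, and so $r\ne d(x)/4$.
\end{proof}

Since the weight $\Pi$ vanishes at the poles, we propagate smallness on thin shells, which can be chosen to avoid them.

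\begin{definition}[Smallness]
Put $S(\rho,\tau)=\{y\in\R^n\colon||y|-\rho|<1/\tau\}$. We say that $u$ is \emph{$\tau$-small at $(x,h)$} if the set of $\rho\in[2,3]$ with $\|u(x+h\,\cdot)\|_{L^2(S(\rho,\tau))}\le e^{-\tau}$ has measure at least $\frac14$.
\end{definition}

\begin{prop}[One step of propagation]\label{PropStep}
There exist $R_0,\Gamma,\tau_0\ge100$, depending only on $n$, with the following property. Let $\tau\ge\tau_0$. Suppose that $\Delta u=Vu+f$ in $B_{R_0}$, where $V$ is bounded and
\[
\|u\|_{W^{2,q}(B_{R_0})}\le e^\tau,\qquad\|f\|_{L^q(B_{R_0})}\le e^{-\Gamma\tau},\qquad\int_{B_{R_0}}|V|^{n/2}\le\frac{\eps\tau}{4\log^2\tau}.
\]
If $u$ is $\Gamma\tau$-small at $(0,1)$, then it is $\tau$-small at $(z,h)$ for all $|z|=10$ and $1\le h\le2$.
\end{prop}

\begin{proof}
Let $N=\lfloor\tau/\log^2\tau\rfloor$, so that $\tau/2\le NL^2\le\tau$. Write $x^*=x/|x|^2$. The Kelvin transform turns $V$ into $V^*(y)=|y|^{-4}V(y^*)$ and preserves $\int|V|^{n/2}$. We restrict $V^*$ to $R_0^{-1}<|y|<1$ and extend it by zero. Lemma~\ref{LemmaPierce} supplies at most $N/2$ poles for $V^*$. We place the remaining poles at the origin. Then $\Pi^*(x):=\Pi(x^*)$ satisfies $\Pi^*\le1$ for $|x|\ge1$, and
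\[
(\Pi^*)^{L^2}\le(2/R_0)^{\tau/4}\quad\text{for }|x|\ge R_0/4.
\]

Pick $\rho\in[2,3]$ with $\|u\|_{L^2(S(\rho,\Gamma\tau))}\le e^{-\Gamma\tau}$. For $0<\eta\le(2\Gamma\tau)^{-1}$, we have the interpolation inequality
\[
\|\nabla u\|_{L^q(S(\rho,2\Gamma\tau))}\lesssim\eta^{-1}\|u\|_{L^q(S(\rho,\Gamma\tau))}+\eta\|D^2u\|_{L^q(B_{R_0})}.
\]
For $\eta=e^{-\Gamma\tau/2}$, the right hand side is $O(e^{\tau-\Gamma\tau/2})$. Let $\chi$ be a cutoff supported in $\rho\le|x|\le R_0/2$ and equal to $1$ for $\rho+(2\Gamma\tau)^{-1}\le|x|\le R_0/4$, with first and second derivatives of size $O((\Gamma\tau)^2)$. By density, \eqref{EqC} applies to the Kelvin transform of $\chi u$. It gives
\begin{equation}\label{EqStep}
\bigl\|(\Pi^*)^{CL^2}\chi u\bigr\|_2\le C_{R_0}(\Gamma\tau)^2e^{C\tau}\bigl(e^{-\Gamma\tau/2}+(2/R_0)^{\tau/4}\bigr),
\end{equation}
where $C$ is independent of $R_0$ and $\Gamma$.

Now let $x=z+hy$ with $y\in S(\rho',\tau)$ and $\rho'\in[2,3]$. Then $\frac72\le|x|\le17$, so $\chi(x)=1$. If $y_j=0$, then $|x^*-y_j|\ge\frac1{17}$. Otherwise, with $\rho_j=|y_j^*-z|/h$,
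\[
|x^*-y_j|=\frac{|x-y_j^*|}{|x||y_j^*|}\gtrsim\min\bigl(1,\bigl||y|-\rho_j\bigr|\bigr).
\]
We have $\int_2^3\log^+|\rho'-\rho_j|^{-1}d\rho'\le2$. Thus, for $\rho'$ in a set of measure at least $\frac12-\frac15$,
\[
\sum_j\log^+|\rho'-\rho_j|^{-1}\le4N,\qquad\min_j|\rho'-\rho_j|\ge\frac1{10N}\ge\frac2\tau.
\]
For such $\rho'$, we get $\Pi^*\ge e^{-CN}$ on $z+hS(\rho',\tau)$. The weight in \eqref{EqStep} is then at least $e^{-C'\tau}$ there, with $C'$ independent of $R_0$ and $\Gamma$. It remains to take $R_0$ and $\Gamma$ large, and then $\tau_0$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMain}}

We use only the assumption \eqref{EqGrowth}. Suppose that $u=0$ on $B(x_*,2r_*)$. Let $\mathbf e$ be a unit vector and $l>0$, and suppose that the $2r_*$-neighborhood $\Omega'$ of the segment from $x_*$ to $x_*+l\mathbf e$ is relatively compact in $\Omega$. We shall show that $u=0$ on $B':=B(x_*+l\mathbf e,r_*)$. Since any two points of $\Omega$ are joined by a polygonal path, this proves the Theorem. Constants may now depend on $u$, $V$, and $\Omega'$.

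\pfstep{Step 1: truncation.} Write $\Delta u=\tilde Vu$ with $|\tilde V|\le|V|$. Summing \eqref{EqGrowth} over dyadic heights shows that $V\in L^{4n/9}(\Omega')$ and
\[
\|V1_{|V|>H}\|_{L^{4n/9}(\Omega')}\lesssim H^{-1/9}\quad\text{for large }H.
\]
We have $u\in L^{p'}_\loc$ and $\frac1q=\frac9{4n}+\frac1{p'}$. Hence $\Delta u\in L^q_\loc(\Omega)$, and so $u\in W^{2,q}_\loc(\Omega)$. For large $k$, put
\[
\tau_k=\Gamma^k,\qquad h_k=\frac1{k\log k},\qquad V_k=\tilde V\,1_{\Omega'\cap\{|V|\le\exp(10\Gamma\tau_k)\}}.
\]
On $\Omega'$, we then have $\Delta u=V_ku+f_k$, where
\begin{equation}\label{EqTrunc}
\|f_k\|_{L^q(\Omega')}\lesssim e^{-10\Gamma\tau_k/9},\qquad\int|V_k|^{n/2}\lesssim\tau_kk^{n-3}\log k.
\end{equation}
Define the exceptional set
\[
\mathcal E_k=\Bigl\{x\colon\int_{B(x,R_0h_{k+1})}|V_k|^{n/2}>\frac{\eps\tau_k}{4\log^2\tau_k}\Bigr\}.
\]
By \eqref{EqTrunc}, Fubini's theorem, and Chebyshev's inequality,
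\begin{equation}\label{EqSum}
|\mathcal E_k|\lesssim h_k^nk^{n-1}\log k=\frac1{k(\log k)^{n-1}},\qquad\text{so}\quad\sum_k|\mathcal E_k|<\infty.
\end{equation}
Rescaling by $h_{k+1}$ preserves $\int|V_k|^{n/2}$, and it changes the norms of $u$ and $f_k$ by at most a power of $k$. For large $k$, Proposition~\ref{PropStep} thus yields the following implication whenever $x\notin\mathcal E_k$ and $B(x,R_0h_{k+1})\subset\Omega'$:
\begin{equation}\label{EqImpl}
u\text{ is $\tau_{k+1}$-small at }(x,h_{k+1})\quad\Longrightarrow\quad u\text{ is $\tau_k$-small at }(x+10h_{k+1}\mathbf e,h_k).
\end{equation}

\pfstep{Step 2: chains.} Fix a large $k_0$. For $x\in B'$ and $k\ge k_0$, put
\[
x_k=x-10(h_{k_0+1}+\dots+h_k)\mathbf e.
\]
Since $\sum h_k=\infty$, there is a first index $k_1$, independent of $x$, with $|x_{k_1}-x|\ge l$. For large $k_0$, the balls $B(x_k,R_0h_k)$, $k_0\le k\le k_1$, lie in $\Omega'$, and $B(x_{k_1},4h_{k_1})\subset B(x_*,2r_*)$. In particular, $u$ is $\tau_{k_1}$-small at $(x_{k_1},h_{k_1})$.

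If $x_{k+1}\notin\mathcal E_k$ for all $k_0\le k<k_1$, then \eqref{EqImpl} shows by descending induction that $u$ is $\tau_{k_0}$-small at $(x,h_{k_0})$. Each map $x\mapsto x_{k+1}$ is a translation. Therefore,
\[
\bigl|\{x\in B'\colon u\text{ is not $\tau_{k_0}$-small at }(x,h_{k_0})\}\bigr|\le\sum_{k\ge k_0}|\mathcal E_k|.
\]
By \eqref{EqSum}, this tends to $0$ as $k_0\to\infty$.

\pfstep{Step 3: conclusion.} By Fatou's lemma, almost every $x\in B'$ has the property that $u$ is $\tau_k$-small at $(x,h_k)$ for infinitely many $k$. Let $x$ be such a point which is also a Lebesgue point of $u$. For these $k$, and for $\rho$ in a subset of $[2,3]$ of measure at least $\frac14$, the average of $|u|$ over $x+h_kS(\rho,\tau_k)$ is $O(\tau_k^{1/2}e^{-\tau_k})$. Integrating over these $\rho$ gives
\[
|u(x)|\lesssim\tau_k^{1/2}e^{-\tau_k}+h_k^{-n}\int_{B(x,4h_k)}|u-u(x)|.
\]
The right hand side tends to $0$. Hence $u=0$ almost everywhere on $B'$, which proves Theorem~\ref{ThmMain} and Remark~\ref{RmkLarger}.\qed

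\end{document}
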